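# THE SHARP THRESHOLD FOR PATHWISE UNIQUENESS OF REFLECTING BROWNIAN MOTION IN $C^{1+\gamma}$ DOMAINS

Claude

*Autonomous unpublished manuscript*

For each $d\ge3$, solutions of the Skorokhod equation are pathwise unique in all $C^{1+\gamma}$ domains in $\mathbb R^d$ if and only if $\gamma\ge1/2$. For $d\ge4$ the threshold is refined to an integral test on the modulus of continuity of the normal vector.

**1. Introduction.** We will determine, in every dimension $d\ge3$, the values of $\gamma$ for which reflecting Brownian motion is pathwise unique in all $C^{1+\gamma}$ domains. First we fix the terminology and state the results.

Points of $\mathbb R^d$ are written $x=(\hat x,x_d)$. A *modulus of index* $\gamma\in(0,1)$ is a continuous nondecreasing function $\omega:(0,1]\to(0,\infty)$ such that $\omega(\lambda r)/\omega(r)\to\lambda^\gamma$ as $r\to0$, for every $\lambda>0$. A domain is $C^{1,\omega}$ if near each boundary point it has the form $\{x_d>\Phi(\hat x)\}$ in some orthonormal coordinates, with
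$$|\nabla\Phi(\hat x)-\nabla\Phi(\hat x')|\le c\,\omega(|\hat x-\hat x'|).$$
The choice $\omega(r)=r^\gamma$ gives the $C^{1+\gamma}$ domains.

Let $\mathbf n$ be the inward unit normal of such a domain $D$. The Skorokhod equation is
$$X_t=X_0+W_t+\int_0^t\mathbf n(X_s)\,dL_s.\tag{1.1}$$
Here $W$ is a $d$-dimensional Brownian motion for some filtration, $X$ and $L$ are continuous and adapted, $X_t\in\overline D$, and $L$ is nondecreasing, starts at $0$ and grows only when $X\in\partial D$. By a *pair* we mean two solutions $(X,L)$ and $(X',L')$ with the same filtration and the same $W$. *Pathwise uniqueness* means that $X=X'$ a.s. for every pair with $X_0=X_0'$. A solution is *strong* if it is adapted to the augmented filtration of $W$.

THEOREM 1.1. *Let $d\ge3$ and $\gamma\in(0,1)$.*

(a) *If $\gamma\ge1/2$, then pathwise uniqueness holds in every $C^{1+\gamma}$ domain in $\mathbb R^d$.*

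(b) *If $\gamma<1/2$, then there is a bounded $C^{1+\gamma}$ domain $D\subset\mathbb R^d$ with the following property.*

(N) *For every $x\in\overline D$ there is a pair with $X_0=X_0'=x$ and $\mathbb P(X_t\ne X'_t\text{ for some }t)>0$, and there is no strong solution starting from $x$.*

The second theorem locates the transition more precisely. Set
$$I(\omega)=\int_0^1\Big(1+\int_r^1\frac{\omega(s)^2}{s^2}\,ds\Big)^{-1}\frac{dr}{r}.$$

THEOREM 1.2. *Let $\omega$ be a modulus with index in $(0,1)$.*

(a) *If $I(\omega)=\infty$ and $d\ge2$, then pathwise uniqueness holds in every $C^{1,\omega}$ domain in $\mathbb R^d$.*

(b) *If $I(\omega)<\infty$ and $d\ge4$, then some bounded $C^{1,\omega}$ domain in $\mathbb R^d$ has property* (N).

For example, let $d\ge4$ and $\omega(r)=r^{1/2}(\log\log(1/r))^b$ near $0$. Then pathwise uniqueness holds in all $C^{1,\omega}$ domains exactly when $b\le1/2$. We do not know whether Theorem 1.2(b) holds for $d=3$ when the index equals $1/2$.

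We will use weak existence and weak uniqueness for (1.1), due to Bass and Hsu ([5], Theorem 4.2). They hold in bounded $C^{1+\gamma}$ domains for all $\gamma>0$ and, by localization, above periodic $C^{1+\gamma}$ graphs. The solution spends zero time on $\partial D$, so $W=\int\mathbf 1_D(X)\,dX$, and the joint law of $(W,X,L)$ is unique as well. By the Yamada–Watanabe argument ([12], Section 5.3), part (a) of either theorem implies that all solutions from a given point are the same function of $W$. In particular, it also covers solutions with different filtrations.

The closest earlier work is that of Bass and Burdzy [2], who proved pathwise uniqueness for $\gamma>1/2$ and conjectured that it fails for $\gamma<1/2$. As evidence they gave a counterexample for a different equation, one with a variable diffusion matrix in a half-space. They also explained that the proof of pathwise uniqueness for all $\gamma>0$ in [5] has a gap, which does not affect weak uniqueness. Theorem 1.1 proves their conjecture in every dimension $d\ge3$ and settles the endpoint. To our knowledge, no counterexample for (1.1) was known in any $C^1$ domain.

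The restriction $d\ge3$ is necessary, because the results of [4] and [1] give pathwise uniqueness in all planar $C^{1+\gamma}$ domains. The paper [4] also contains counterexamples in certain Lipschitz domains in $\mathbb R^3$. Later work treats non-Lipschitz coefficients under an exterior sphere condition [11], nonuniqueness for oblique reflection in a quadrant [3], and nonuniqueness for equations with irregular drift [10].

As in [2], we study the difference of two solutions in harmonic coordinates. Its horizontal part $z$ is a martingale. Uniqueness follows by applying a logarithmic estimate of the kind used in [2] separately on each of a sequence of scales.

For the counterexamples, the boundary is a lacunary sum of plane waves in finitely many directions $k$, and each wave moves $z$ along its own direction. After averaging over the position of $X$, the motion of $z$ resembles the separation of two particles in a rough Kraichnan flow [8, 13]. We use this analogy only as a guide. When $d=3$ we take two *nearly parallel* directions. The two coordinates of $z$ in this basis then move at nearly equal speeds, so $z$ behaves like a time-changed planar Brownian motion, and a small power of its norm grows on average. We make the averaging rigorous by adding an explicit corrector to the test function, a device from homogenization theory [14].

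Section 2 contains the analytic estimates. Uniqueness is proved in Section 3, and the counterexamples are constructed in Section 4.

**2. Estimates for harmonic coordinates.** The letter $c$ denotes positive constants whose values may change, and $f\asymp g$ means that $f/g$ lies between two such constants. The standard basis of $\mathbb R^d$ is $e_1,\dots,e_d$.

Replacing $\omega$ by a function comparable to it near $0$ changes neither the class of domains nor the finiteness of $I(\omega)$. By the smooth variation theorem ([6], Theorem 1.8.2), we may assume that $t\mapsto\log\omega(e^t)$ is smooth, with first derivative tending to $\gamma$ and higher derivatives tending to $0$ as $t\to-\infty$. After a modification away from $0$, we may therefore assume that $\omega\in C^\infty(0,\infty)$, $\omega(1)=1$, and
$$\alpha\le\frac{r\omega'(r)}{\omega(r)}\le\beta,\qquad r^2|\omega''(r)|\le c\,\omega(r),\qquad r>0,\tag{2.1}$$
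where $0<\alpha<1/2$, $\alpha\le\beta<1$, and $\omega(r)=cr^\alpha$ for $r\ge2$. If $\omega(r)=r^\gamma$ with $\gamma<1/2$, we use this formula for all $r>0$. By (2.1), $\lambda^\beta\omega(r)\le\omega(\lambda r)\le\lambda^\alpha\omega(r)$ for $\lambda\le1$.

Let
$$g(r)=\frac{\omega(r)^2}{r^2},\qquad J(r)=\int_r^\infty g(s)\,ds,\qquad m(y,r)=\frac{r\,\omega(y+r)}{y+r}.$$
Then $I(\omega)<\infty$ if and only if $\int_0^1dr/(rJ(r))<\infty$. Since $\omega$ increases, $\omega(s)/s$ decreases and $\int_0^2\omega(s)\,ds/s<\infty$, we have
$$rg(r)\le J(r)\quad(r>0),\qquad J(r)\le c\,\frac{\omega(r)}r\quad(r\le2),\qquad\int_0^2J(s)\,ds<\infty.\tag{2.2}$$
It follows that $rJ(r)$ is nondecreasing, that $J(2r)\asymp J(r)$, and that $|J^{(j)}(r)|\le cr^{-j}J(r)$ for $j\le3$.

The function $m$ increases in $r$, and $m(y,2r)\le2m(y,r)$. Moreover,
$$m(y,r)\asymp\omega(r)\ \text{ if }r\ge y/8,\qquad m(y,r)\asymp r\omega(y)/y\ \text{ if }r<y/8.\tag{2.3}$$

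Write
$$\|f\|_\omega=\sup|f|+\sup_{x\ne x'}\frac{|f(x)-f(x')|}{\omega(|x-x'|)}.$$
Let $S=\mathbb R^{d-1}\times[0,4]$. "Periodic" will mean $2\pi$-periodic in each of $x_1,\dots,x_{d-1}$, and integrals over $S$ are taken over one period. Let $\mathcal H_1$ be the space of periodic $W^{1,2}$ functions on $S$ that vanish on $\{x_d=4\}$. Let $\mathcal H_0$ be the subspace of those that also vanish on $\{x_d=0\}$.

LEMMA 2.1. *Let $\mathcal H$ be $\mathcal H_0$ or $\mathcal H_1$. There are $c_1,c_2>0$ with the following property. If $A$ is a periodic matrix field on $S$ with $\|A-\mathrm{Id}\|_\omega\le c_1$, and $\mathbf f$ is a periodic vector field with $\|\mathbf f\|_\omega<\infty$, then some $w\in\mathcal H$ satisfies $\|\nabla w\|_\omega\le c_2\|\mathbf f\|_\omega$ and*
$$\int_S(A\nabla w-\mathbf f)\cdot\nabla\psi=0,\qquad\psi\in\mathcal H.$$

PROOF. When $A=\mathrm{Id}$ there is a unique weak solution, and we write $\nabla w=T\mathbf f$. The classical Schauder estimates for the Dirichlet and conormal problems say that the linear operator $T$ is bounded on periodic $C^\theta(S)$ fields for each $\theta\in(0,1)$; see [9], Section 8.11, and [15], Chapter 3.

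Suppose $\|\mathbf f\|_\omega\le1$ and $t\in(0,1]$. Extend $\mathbf f$ evenly across the faces of $S$, and let $\mathbf f_t$ be its mollification at scale $t$. Then $|\mathbf f-\mathbf f_t|\le c\omega(t)$, $|\nabla\mathbf f_t|\le c\omega(t)/t$ and $\|\mathbf f_t\|_\omega\le c$. By (2.1),
$$\|\mathbf f-\mathbf f_t\|_{C^\alpha}\le c\omega(t)t^{-\alpha},\qquad\|\mathbf f_t\|_{C^\beta}\le c\omega(t)t^{-\beta}.$$
Applying $T$ to the two pieces gives $|T\mathbf f(x)-T\mathbf f(x')|\le c\omega(t)$ whenever $|x-x'|=t$. Taking $t=1$ also bounds $\sup|T\mathbf f|$. So $T$ is bounded in the norm $\|\cdot\|_\omega$.

For general $A$ and small $c_1$, solve $\nabla w=T(\mathbf f-(A-\mathrm{Id})\nabla w)$ by the contraction principle. $\square$

Let $\varphi$ be a periodic $C^1$ function on $\mathbb R^{d-1}$. Let $u_1,\dots,u_{d-1}$ be periodic $C^1$ functions on $S$, harmonic in the interior, such that
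$$\partial_du_i(\hat x,0)=\partial_i\varphi(\hat x),\qquad\|\nabla\varphi\|_\omega+\sum_{i<d}\|\nabla u_i\|_\omega\le M.\tag{2.4}$$
Lemma 2.1, with $\mathcal H=\mathcal H_1$, $A=\mathrm{Id}$ and $\mathbf f=(\partial_i\varphi)e_d$, provides such functions with $M\le c\|\nabla\varphi\|_\omega$. In Section 4 they will be explicit.

For $\eta>0$ put
$$\Phi=\eta\varphi,\qquad D=\{x_d>\Phi(\hat x)\},\qquad\Gamma(x)=(\hat x,x_d-\Phi(\hat x)),\qquad D^*=\Gamma^{-1}(S),$$
and let $\Gamma_d$ be the last component of $\Gamma$. Two points $x,x'$ satisfy the *cone condition* if
$$|x'_d-x_d|\le M\eta\,|\hat x'-\hat x|.\tag{2.5}$$

Parts (a)–(c) of the next proposition correspond to Lemma 3.1 of [2]. The counterexamples depend on the expansion in part (d).

PROPOSITION 2.2. *There are $\eta_0,c>0$, depending only on $d,\omega$ and $M$, such that for $\eta\le\eta_0$ there is a $C^1$ map $H=(h_1,\dots,h_d)=(\hat H,h_d)$ on $D^*$ with the following properties.*

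(a) *Each $h_i$ is harmonic in the interior of $D^*$. On $\partial D$ we have $h_d=0$, and $\nabla h_i\cdot\mathbf n=0$ for $i<d$.*

(b) *We have $|\nabla h_i-e_i|\le c\eta$, $|h_d-\Gamma_d|\le c\eta\Gamma_d$, and*
$$|H(x')-H(x)-(x'-x)|\le c\eta|x'-x|.$$

(c) *If $x,x'\in D^*$ and $y=h_d(x)\le1$, then for $i\le d$,*
$$|\nabla h_i(x')-\nabla h_i(x)|\le c\eta\,m(y,|x'-x|).$$

(d) *If in addition* (2.5) *holds and $z=\hat H(x')-\hat H(x)$, then $|z|/2\le|x'-x|\le2|z|$, and for $i<d$,*
$$\big|\nabla h_i(x')-\nabla h_i(x)-\eta[\nabla u_i(\hat x+z,y)-\nabla u_i(\hat x,y)]\big|\le c\eta^{1+\alpha}m(y,|z|).$$

PROOF. The Jacobian matrix $P$ of $\Gamma$ depends only on $\hat x$ and has determinant $1$. Let $A=PP^T$. Then $\|A-\mathrm{Id}\|_\omega\le c\eta$, and for $i<d$ we have $P^Te_i=e_i$ and $Ae_i=e_i-\eta(\partial_i\varphi)e_d$.

For $i<d$, let $w_i\in\mathcal H_1$ be given by Lemma 2.1 with $\mathbf f=\eta(\mathrm{Id}-A)\nabla u_i$. Let $w_d\in\mathcal H_0$ be given by the lemma with $\mathbf f=(\mathrm{Id}-A)e_d$. Thus $\|\nabla w_i\|_\omega\le c\eta^2$ for $i<d$, and $\|\nabla w_d\|_\omega\le c\eta$. Set
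$$\tilde h_i=x_i+\eta u_i+w_i\quad(i<d),\qquad\tilde h_d=x_d+w_d,\qquad h_i=\tilde h_i\circ\Gamma.$$
For $i<d$ and $\psi\in\mathcal H_1$, (2.4) gives
$$\int_SA\nabla\tilde h_i\cdot\nabla\psi=\int_S\big[e_i+\eta(\nabla u_i-(\partial_i\varphi)e_d)\big]\cdot\nabla\psi=0.$$
Similarly, $\int_SA\nabla\tilde h_d\cdot\nabla\psi=0$ for $\psi\in\mathcal H_0$. After a change of variables these identities are the weak form of (a). The functions are $C^1$ up to the boundary, so (a) holds pointwise.

Since $\nabla h_i=P^T(\nabla\tilde h_i)\circ\Gamma$, we have
$$\|\nabla h_i-e_i\|_\omega\le c\eta\quad(i\le d),\qquad\|\nabla h_i-e_i-\eta(\nabla u_i)\circ\Gamma\|_\omega\le c\eta^2\quad(i<d).\tag{2.6}$$
Both $\Gamma$ and $(\tilde h_1,\dots,\tilde h_d)$ differ from the identity by maps with Lipschitz constant at most $c\eta$, and $w_d=0$ on $\{x_d=0\}$. This proves (b).

Let $r=|x'-x|$. If $r\ge y/8$, then (c) follows from (2.6) and (2.3). If $r<y/8$, we use the interior gradient estimate: a harmonic function with oscillation at most $a$ on a ball of radius $y/2$ has gradient at most $ca/y$ on the concentric ball of radius $y/4$. Applied to $\nabla h_i$ on $B(x,y/2)\subset D^*$, this gives (c).

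For (d), put $\zeta=(\hat x,y)$ and $\zeta'=(\hat x+z,y)$. By (b) and (2.5),
$$|(\zeta'-\zeta)-(x'-x)|\le c\eta r,\qquad|\Gamma(\xi)-(\zeta+\xi-x)|\le c\eta(y+|\xi-x|),\quad\xi\in D^*.\tag{2.7}$$
The first inequality gives the comparison of $|z|$ with $r$.

If $r\ge y/8$, then $|\Gamma(x)-\zeta|+|\Gamma(x')-\zeta'|\le c\eta r$. By (2.6), the left side in (d) is at most
$$c\eta^2\omega(r)+c\eta\,\omega(\eta r)\le c\eta^{1+\alpha}\omega(r).$$

If $r<y/8$, consider the harmonic function
$$f(\xi)=\nabla h_i(\xi)-\eta\nabla u_i(\zeta+\xi-x),\qquad\xi\in B(x,y/2).$$
By (2.6) and (2.7) its oscillation is at most $c\eta^{1+\alpha}\omega(y)$. Hence $|f(x')-f(x)|\le c\eta^{1+\alpha}r\omega(y)/y$. The gradient estimate for $\nabla u_i$ on $B(\zeta,y/2)$ also gives
$$\eta|\nabla u_i(\zeta+x'-x)-\nabla u_i(\zeta')|\le c\eta^2r\omega(y)/y.$$
In both cases (d) follows from (2.3). $\square$

**3. Pathwise uniqueness.** Let $D$ and $H$ be as in Proposition 2.2. We decrease $\eta_0$ so that $M\eta_0\le1/2$, so that $H$ changes distances by a factor of at most $2$, and so that $h_d/\Gamma_d$, $|\nabla h_d|^2$ and $\nabla h_d\cdot\mathbf n$ lie in $[1/2,2]$. The first lemma and its proof are those of [2], Lemma 3.2.

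LEMMA 3.1. *As long as a solution $X$ of* (1.1) *satisfies $\Gamma_d(X)\le3$, we have $dh_i(X)=\nabla h_i(X)\cdot dW$ for $i<d$, and*
$$dh_d(X)=\nabla h_d(X)\cdot dW+(\nabla h_d\cdot\mathbf n)(X)\,dL.$$

PROOF. Apply Itô's formula to the smooth harmonic functions $h_i(\cdot+se_d)$ and let $s\downarrow0$. The functions and their gradients converge uniformly. Then use Proposition 2.2(a). $\square$

PROPOSITION 3.2. *Suppose $I(\omega)=\infty$. Let $X,X'$ be a pair defined up to a stopping time $\tau\le1$, with $X_0=X_0'$, and suppose both stay in $\{x\in D^*:h_d(x)\le1\}$. Then $X=X'$ on $[0,\tau]$ a.s.*

PROOF. Write $y_t=h_d(X_t)$ and $Z_t=H(X_t')-H(X_t)$. Lemma 3.1 gives $\mathbb EL_\tau\le2$. Let $\varepsilon\in(0,1)$, and let $T'\le T\le\tau$ be stopping times.

The function $G(y)=\int_0^yJ(s+\varepsilon)\,ds$ is bounded on $[0,1]$, uniformly in $\varepsilon$, by (2.2). It satisfies $G'(0)=J(\varepsilon)$ and $G''(y)=-g(y+\varepsilon)$. Itô's formula for $G(y_t)$ yields
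$$\mathbb E\int_{T'}^Tg(y_t+\varepsilon)\,dt\le c+cJ(\varepsilon)\,\mathbb E(L_T-L_{T'}).\tag{3.1}$$

Next apply Itô's formula to $f(Z)=\log(\varepsilon^2+|Z|^2)$. The last coordinate of $Z$ is nonnegative when $L$ grows and nonpositive when $L'$ grows. Hence the boundary terms are nonpositive. By Proposition 2.2(b) and (c), the drift is at most
$$c\,\frac{m(y_t,|Z_t|)^2}{\varepsilon^2+|Z_t|^2}\le c\,g(y_t+\varepsilon).$$
For this inequality, use the monotonicity of $g$ if $|Z_t|\ge\varepsilon$ and that of $m$ otherwise. Combining it with (3.1),
$$\mathbb E[f(Z_T)-f(Z_{T'})]\le c+cJ(\varepsilon)\,\mathbb E(L_T-L_{T'}).\tag{3.2}$$

Let $\varepsilon_n=\exp(-2^n)$ and $T_n=\tau\wedge\inf\{t:|Z_t|\ge\varepsilon_n\}$. If the proposition is false, there is $p_0>0$ such that $\mathbb P(|Z_{T_n}|=\varepsilon_n)\ge p_0$ for all large $n$.

Take $\varepsilon=\varepsilon_{n+1}$, $T'=T_{n+1}$ and $T=T_n$ in (3.2). We always have $f(Z_{T'})\le\log(2\varepsilon^2)$ and $f(Z_T)\ge\log\varepsilon^2$. With probability at least $p_0$ we have $f(Z_T)\ge\log\varepsilon^2+2^{n+1}$. So the left side of (3.2) is at least $p_02^{n+1}-\log2$. For large $n$ this gives
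$$\mathbb E(L_{T_n}-L_{T_{n+1}})\ge\frac{cp_02^{n+1}}{J(\varepsilon_{n+1})}\ge cp_0\int_{\varepsilon_{n+2}}^{\varepsilon_{n+1}}\frac{dr}{rJ(r)}.$$
The left sides have sum at most $2$, while the sum of the right sides diverges. This is a contradiction. $\square$

PROOF OF THEOREMS 1.2(a) AND 1.1(a). Consider a boundary point of a $C^{1,\omega}$ domain. Choose coordinates centered there in which the boundary is the graph of $\Phi_0$, with $\Phi_0(0)=0$ and $\nabla\Phi_0(0)=0$. Multiply $\lambda^{-1}\Phi_0(\lambda\hat x)$ by a fixed smooth cutoff that equals $1$ for $|\hat x|\le1$ and $0$ for $|\hat x|\ge2$, and extend the product periodically. By (2.1), the result has the form $\lambda^\alpha\varphi$, with $\|\nabla\varphi\|_\omega$ bounded as $\lambda\to0$.

Proposition 3.2 therefore applies for small $\lambda$, with $\eta=\lambda^\alpha$. By Brownian scaling, each boundary point has a neighborhood such that a pair starting together in it stays together for a positive time. The same is obvious for interior points.

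Now take any pair with $X_0=X_0'$, and let $T=\inf\{t:X_t\ne X_t'\}$. Countably many of these neighborhoods cover the closure of the domain. If $\mathbb P(T<\infty)>0$, then $X_T=X_T'$ belongs to one of them with positive probability. Conditioning on this event and shifting time by $T$ contradicts the definition of $T$.

This proves Theorem 1.2(a). Theorem 1.1(a) follows because $I(r^\gamma)=\infty$ for $\gamma\ge1/2$. $\square$

**4. Counterexamples.** We treat two cases together.

*Case I:* $d=3$ and $\omega(r)=r^\gamma$, with $0<\gamma<1/2$.

*Case II:* $d=4$, $\omega$ has index $1/2$, and $I(\omega)<\infty$.

In both cases
$$\Theta(r)=\int_0^r\frac{ds}{sJ(s)}$$
is finite and tends to $0$ with $r$. Since $sJ(s)$ is nondecreasing, $\Theta\ge1/J$.

Put $\omega_n=\omega(2^{-n})$ for $n\ge0$. By (2.1), for $0<r\le1$,
$$\sum_{2^n\le1/r}2^n\omega_n\le c\,\frac{\omega(r)}r,\qquad\sum_{2^n>1/r}\omega_n\le c\,\omega(r),\qquad J_0(r):=\sum_{2^n\le1/r}2^n\omega_n^2\asymp J(r).\tag{4.1}$$
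Let
$$b(s)=\sum_{n\ge0}2^{-n}\omega_n^2\,(1-\cos(2^ns)).$$
For a vector $k$, write $\partial_k=k\cdot\nabla$. The first lemma chooses the directions of the waves.

LEMMA 4.1. *There are a finite set $K\subset\mathbb Z^{d-1}$ of pairwise linearly independent vectors of a common length $\kappa$, an inner product norm $|\cdot|_*$ on $\mathbb R^{d-1}$, and constants $r_0\in(0,1]$ and $\delta>0$, such that $V(z)=\Theta(|z|_*)$ satisfies*
$$\frac1\kappa\sum_{k\in K}b(k\cdot z)\,\partial_k^2V(z)\ge2\delta,\qquad0<|z|\le r_0.\tag{4.2}$$

PROOF. *Case I.* Here $\Theta(r)=r^p$ with $p=1-2\gamma$. For $0<|s|\le1$,
$$b(s)\ge c|s|^{1+2\gamma},\qquad|b'(s)|\le\sum_n2^{-2n\gamma}\min(1,2^n|s|)\le c|s|^{2\gamma}.\tag{4.3}$$
The lower bound comes from the term with $1/2<2^n|s|\le1$.

Take $K=\{k_1,k_2\}$, with $k_1=(N,1)$ and $k_2=(N,-1)$ for a large integer $N$. Write $z=a_1k_1+a_2k_2$, and set $|z|_*=|a|=(a_1^2+a_2^2)^{1/2}$. Then $\partial_{k_j}=\partial/\partial a_j$. With $s_j=k_j\cdot z$ and $b_j=b(s_j)$, differentiation gives
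$$\sum_{j=1}^2b_j\partial_{k_j}^2V=\frac p2|a|^{p-4}\Big[p(b_1+b_2)|a|^2-(2-p)(b_1-b_2)(a_1^2-a_2^2)\Big].\tag{4.4}$$

We have $s_1-s_2=2(a_1-a_2)$ and $s_1+s_2=2N^2(a_1+a_2)$. Suppose that $\bar s=\max(|s_1|,|s_2|)\le1$. Then $|a_1+a_2|\le\bar s/N^2$, and (4.3) gives $|b_1-b_2|\le c\bar s^{2\gamma}|a_1-a_2|$. Therefore
$$|(b_1-b_2)(a_1^2-a_2^2)|\le cN^{-2}\bar s^{1+2\gamma}|a|^2\le cN^{-2}(b_1+b_2)|a|^2,$$
where $c$ depends only on $\gamma$. Fix $N$ so large that (4.4) is at least $\frac14p^2|a|^{p-2}(b_1+b_2)$. For this $N$ we have $\bar s\asymp|a|\asymp|z|$. Since $p-2+1+2\gamma=0$, (4.2) follows from (4.3).

*Case II.* Let $K$ consist of the eight vectors $k=(5,\theta)$ with $\theta=(\pm1,\pm2)$ or $\theta=(\pm2,\pm1)$. For $z=(t,w)\in\mathbb R\times\mathbb R^2$ put $|z|_*^2=t^2+6|w|^2$ and $\ell(z)=\log|z|_*$. With $\xi=\theta\cdot w$, we have $k\cdot z=5t+\xi$ and
$$|z|_*^4\,\partial_k^2\ell(z)=55(t^2+6|w|^2)-2(5t+6\xi)^2.$$
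Averaged over $K$, the odd powers of $\xi$ vanish, $\xi^2$ has mean $\frac52|w|^2$, and $\xi^4$ has mean $\frac{17}2|w|^4+7w_1^2w_2^2\le\frac{41}4|w|^4$. Hence
$$\begin{aligned}\frac{|z|_*^4}8\sum_{k\in K}(k\cdot z)^2\partial_k^2\ell&\ge55\big(25t^2+\tfrac52|w|^2\big)(t^2+6|w|^2)-\big(1250t^4+7625t^2|w|^2+738|w|^4\big)\\&=125t^4+\tfrac{1525}2t^2|w|^2+87|w|^4.\end{aligned}$$
Thus $\sum_k(k\cdot z)^2\partial_k^2\ell\ge c_1>0$.

Let $r=|z|\le1$. For $|s|\le\kappa r$, Taylor's formula and (4.1) give
$$\big|b(s)-\tfrac12s^2J_0(r)\big|\le cr^4\sum_{2^n\le1/r}2^{3n}\omega_n^2+2\sum_{2^n>1/r}2^{-n}\omega_n^2\le cr\,\omega(r)^2.$$
The function $s\mapsto\Theta(e^s)$ is convex, with derivative $1/J(e^s)$. So $\partial_k^2V\ge\partial_k^2\ell/J(|z|_*)$. Using $b\ge0$ and $|\partial_k^2\ell|\le cr^{-2}$, we obtain
$$\sum_kb(k\cdot z)\partial_k^2V\ge\frac{\frac12c_1J_0(r)-c\,rg(r)}{J(|z|_*)}.$$
The index is $1/2$, so Fatou's lemma shows that
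$$\frac{J(r)}{rg(r)}=\int_1^\infty\frac{\omega(\lambda r)^2}{\omega(r)^2}\,\frac{d\lambda}{\lambda^2}\to\infty\qquad\text{as }r\to0.$$
Since $J_0(r)\asymp J(r)\asymp J(|z|_*)$, (4.2) holds for small $r_0$. $\square$

We now define the boundary. Let
$$\varphi(\hat x)=\sum_{k\in K}\sum_{n\ge0}2^{-n}\omega_n\cos(2^nk\cdot\hat x),$$
$$u_i(\hat x,y)=\sum_{k\in K}\sum_{n\ge0}\frac{k\cdot e_i}\kappa\,2^{-n}\omega_n\,e^{-2^n\kappa y}\sin(2^nk\cdot\hat x),\qquad i<d.$$
The $u_i$ are harmonic. By (4.1), $\sum_n\omega_n\min(1,2^nr)\le c\omega(r)$, so (2.4) holds for some $M$.

For $\zeta=(\hat x,y)$ and $z\ne0$, put
$$U_i(\zeta,z)=\nabla u_i(\hat x+z,y)-\nabla u_i(\hat x,y),\qquad Q(\zeta,z)=\sum_{i,j<d}\partial_i\partial_jV(z)\;U_i\cdot U_j.$$
Waves with different $(k,n)$ are orthogonal over a period. So the mean of $Q$ with respect to $\hat x$ is
$$\overline Q(y,z)=2\sum_{k,n}\omega_n^2\,e^{-2^{n+1}\kappa y}\,(1-\cos(2^nk\cdot z))\,\partial_k^2V(z).$$
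Thus (4.2) says that
$$\int_0^\infty\overline Q(y,z)\,dy\ge2\delta,\qquad0<|z|\le r_0.\tag{4.5}$$
The corrector in the next lemma turns this averaged inequality into pointwise ones. We abbreviate $r=|z|$, $v=1/J(r)$ and $m=m(y,r)$.

LEMMA 4.2. *There is a $C^2$ function $\chi(\zeta,z)$ on $\{0\le y\le1,\ 0<r\le r_0\}$, periodic in $\hat x$, such that:*

(a) $Q+\Delta_\zeta\chi=\delta vr^{-2}m^2$;

(b) $\partial_y\chi\ge\delta$ *and* $|\nabla_\zeta\chi|\le c$ *when* $y=0$;

(c) $|\chi|\le cv$, *and* $|\nabla_\zeta^j\nabla_z^{2-j}\chi|\le cvr^{-2}m^j$ *for* $j=0,1,2$.

PROOF. Let $\Lambda=\{\pm2^nk:k\in K,\ n\ge0\}$. We can write
$$U_j=\sum_{q\in\Lambda}a_{q,j}\,(e^{\mathrm iq\cdot z}-1)\,e^{\mathrm iq\cdot\hat x-|q|y},\qquad a_{q,j}\in\mathbb C^d,\quad|a_{q,j}|\le c\,\omega(1/|q|).$$
For $q,q'\in\Lambda$ put $\mu=q+q'$ and $\lambda=|q|+|q'|$. Then
$$Q=\sum_{q,q'}C_{qq'}(z)\,e^{\mathrm i\mu\cdot\hat x-\lambda y},$$
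where $C_{qq'}=(e^{\mathrm iq\cdot z}-1)(e^{\mathrm iq'\cdot z}-1)\sum_{i,j}\partial_i\partial_jV\,a_{q,i}\cdot a_{q',j}$.

The bounds on the derivatives of $J$ give $|\nabla^jV|\le cvr^{-j}$ for $1\le j\le4$. Also,
$$|\nabla_z^l(e^{\mathrm iq\cdot z}-1)|\le c\min(1,|q|r)(|q|+1/r)^l,\qquad l=0,1,2.$$
With $\rho_q=\omega(1/|q|)\min(1,|q|r)$, we conclude that
$$|\nabla_z^lC_{qq'}|\le cvr^{-2}\rho_q\rho_{q'}(\lambda+1/r)^l,\qquad l=0,1,2.\tag{4.6}$$

Either $\mu=0$ or $c\lambda\le|\mu|\le\lambda$. Indeed, if $q$ and $q'$ are multiples of different elements of the finite set $K$, this follows from linear independence. If they are multiples of the same element, it holds because $|2^n\pm2^{n'}|$ is either zero or at least $\frac12\max(2^n,2^{n'})$.

Define
$$\chi_{qq'}(\zeta)=\begin{cases}-\lambda^{-2}e^{-\lambda y},&\mu=0,\\[4pt]\displaystyle\frac{e^{\mathrm i\mu\cdot\hat x}}{2|\mu|}\int_{-\infty}^\infty e^{-|\mu||y-s|-\lambda|s|}\,ds,&\mu\ne0.\end{cases}$$
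In both cases $\Delta\chi_{qq'}=-e^{\mathrm i\mu\cdot\hat x-\lambda y}$ for $y\ge0$. At $y=0$, the derivative $\partial_y\chi_{qq'}$ equals $1/\lambda$ if $\mu=0$, and it vanishes by symmetry if $\mu\ne0$.

The integrand above is at most $e^{-|\mu|y/2-\lambda|s|/2}$. Using the differential equation to bound $\partial_y^2\chi_{qq'}$, we find $c_0>0$ such that $|\nabla^j\chi_{qq'}|\le c\lambda^{j-2}e^{-c_0\lambda y}$ for $j\le2$. Together with (4.6), this gives, for $j+l\le2$,
$$|\nabla_\zeta^j\nabla_z^l(C_{qq'}\chi_{qq'})|\le cvr^{-2}\rho_q\rho_{q'}\,\lambda^{j+l-2}\Big(1+\frac1{\lambda r}\Big)^le^{-c_0\lambda y}.\tag{4.7}$$

To sum these bounds we use three inequalities:
$$\sum_q\rho_qe^{-c_0|q|y}\le cm,\qquad\sum_q\rho_q\Big(1+\frac1{|q|r}\Big)\le c,\qquad\sum_{q,q'}\frac{\rho_q\rho_{q'}}\lambda\le cr^2J(r).\tag{4.8}$$
For the first, let $t=y+r$. The terms with $|q|\le1/t$ contribute at most $cr\omega(t)/t$. The other terms contribute at most $c\omega(t)$ if $r\ge y$, and at most $r\omega(t)\sum_q|q|e^{-c_0|q|y}\le cr\omega(t)/y$ if $r<y$. Each of these bounds is at most $cm$.

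The second sum is at most $2\sum_q\omega(1/|q|)$. For the third, note that the symmetric matrix $(|q||q'|)^{1/2}/\lambda$ has bounded row sums. By the Cauchy–Schwarz inequality, (4.1) and (2.2), the third sum is at most
$$c\sum_q\rho_q^2/|q|\le cr^2J(r)+cr\omega(r)^2\le cr^2J(r).$$

Set $\chi_1=\sum_{q,q'}C_{qq'}\chi_{qq'}$. By (4.7), this series and its derivatives up to order two converge uniformly on $\{y\ge0\}$ when $r$ is bounded away from $0$. The sum is real, by the symmetry $(q,q')\mapsto(-q,-q')$. We have $\Delta_\zeta\chi_1=-Q$, and at $y=0$,
$$\partial_y\chi_1=\int_0^\infty\overline Q\,dy\ge2\delta.$$

The function $\chi_1$ satisfies (c). For $j+l=2$, bound the sum of (4.7) by a product of two sums, of which $j$ are of the first type in (4.8) and $l$ are of the second type. For $j=l=0$, use $(\lambda r)^{-2}\le(|q|r)^{-1}(|q'|r)^{-1}$ and the second inequality in (4.8). The third inequality gives $|\nabla_\zeta\chi_1|\le cvJ(r)=c$.

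Finally, let
$$\chi_2=-\delta v\int_r^{r+y}J(s)\,ds.$$
Then $\Delta_\zeta\chi_2=\delta vg(r+y)=\delta vr^{-2}m^2$, and $\partial_y\chi_2=-\delta$ at $y=0$. By (2.2), the integral and its first two derivatives in $r$ are bounded by $c$, $c/r$ and $c/r^2$, respectively. Hence $|\chi_2|\le cv$ and $|\nabla_z^2\chi_2|\le cvr^{-2}$. Again by (2.2),
$$|\nabla_z\partial_y\chi_2|\le cvr^{-1}J(r+y)\le cvr^{-2}m.$$
So $\chi=\chi_1+\chi_2$ has all the required properties. $\square$

From now on $D=\{x_d>\eta\varphi(\hat x)\}$ with $\eta\le\eta_0$, and $H$ is given by Proposition 2.2. Note that $V$ and $\chi$ do not depend on $\eta$. We need two pathwise facts. The first is an analogue of the monotonicity of synchronous couplings in planar lip domains; compare [4].

LEMMA 4.3. (a) *If a pair satisfies the cone condition* (2.5) *at time $0$, then it does so at all times.*

(b) *Let $f$ be right continuous with left limits. Suppose $X_t=f_t+\int_0^t\mathbf n(X_s)\,dL_s\in\overline D$, where $L$ is continuous and nondecreasing and $dL$ is carried by $\{t:X_t\in\partial D\}$. Then*
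$$L_t-L_s\le3\sup_{s\le s'\le t'\le t}|f_{t'}-f_{s'}|.$$

PROOF. Let $\theta=M\eta\le1/2$. Then $|\nabla\Phi|\le\theta$, so
$$\mathbf n_d-\theta|\hat{\mathbf n}|\ge\frac{1-\theta^2}{\sqrt{1+\theta^2}}\ge\frac12.\tag{4.9}$$

(a) Let $R=(X'-X)_d-\theta|\hat X'-\hat X|$. While $R>0$, the point $X'$ is not on $\partial D$, so $d(X'-X)=-\mathbf n(X)\,dL$. By (4.9), $R$ does not increase on any interval on which it is positive. Since $R$ is continuous and $R_0\le0$, it never becomes positive. Now exchange $X$ and $X'$.

(b) If $s'<t'$ and $X_{s'},X_{t'}\in\partial D$, then $(X_{t'}-X_{s'})_d\le\theta|\hat X_{t'}-\hat X_{s'}|$. With (4.9), this gives
$$\tfrac12(L_{t'}-L_{s'})\le(1+\theta)|f_{t'}-f_{s'}|.$$
Take the supremum over such $s',t'\in[s,t]$. $\square$

Let $\mathcal O$ be the set of $(x,x')\in D^*\times D^*$ that satisfy (2.5), $h_d(x)\le1$ and $0<|\hat H(x')-\hat H(x)|\le r_0$. For small $\eta$, both points then lie in $\{\Gamma_d<3\}$. On $\mathcal O$ define
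$$F(x,x')=V(z)+\eta^2\chi(\zeta,z),\qquad z=\hat H(x')-\hat H(x),\quad\zeta=(\hat x,h_d(x)).$$

PROPOSITION 4.4. *For all sufficiently small $\eta$ we have $0\le F\le2V(z)$, and for every pair the process*
$$F(X_t,X_t')-\tfrac12\delta\eta^2L_t$$
*is a local submartingale as long as $(X_t,X_t')\in\mathcal O$.*

PROOF. The constants in this proof do not depend on $\eta$. The first claim follows from $|\chi|\le cv\le cV$.

By Lemma 3.1, $dz_i=\Sigma_i\cdot dW$, where $\Sigma_i=\nabla h_i(X')-\nabla h_i(X)$. Also,
$$d\zeta=\sigma\,dW+\sigma\mathbf n(X)\,dL,$$
where $\sigma$ is the matrix with rows $e_1,\dots,e_{d-1},\nabla h_d(X)$. The local time $L'$ appears in neither equation. By Proposition 2.2,
$$|\sigma-\mathrm{Id}|\le c\eta,\qquad|\sigma\mathbf n-e_d|\le c\eta,\qquad|\Sigma_i|\le c\eta m,\qquad|\Sigma_i-\eta U_i|\le c\eta^{1+\alpha}m.$$

Put $\Upsilon=vr^{-2}m^2$. Since $|\nabla^2V|\le cvr^{-2}$, the drift of $V(z)$ is
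$$\tfrac12\sum_{i,j}\partial_i\partial_jV\,\Sigma_i\cdot\Sigma_j\ge\tfrac12\eta^2Q-c\eta^{2+\alpha}\Upsilon.$$
The drift of $\chi(\zeta,z)$ has three parts, which we estimate by Lemma 4.2(c). The part containing $\nabla_\zeta^2\chi$ differs from $\frac12\Delta_\zeta\chi$ by at most $c\eta\Upsilon$. The part containing $\nabla_\zeta\nabla_z\chi$ is bounded by $c(vr^{-2}m)(\eta m)=c\eta\Upsilon$. The part containing $\nabla_z^2\chi$ is bounded by $c\eta^2\Upsilon$.

By Lemma 4.2(a), the drift of $F$ is therefore at least $\eta^2(\delta/2-c\eta^\alpha)\Upsilon$. By Lemma 4.2(b), the coefficient of $dL$ is
$$\eta^2\nabla_\zeta\chi\cdot\sigma\mathbf n\ge\eta^2(\delta-c\eta).$$
For small $\eta$ the drift is nonnegative and this coefficient is at least $\delta\eta^2/2$. $\square$

We will construct pairs by concatenation. The law of $(W,X,L)$ is unique and depends measurably on the starting point. Given $x$ and $x'$, take solutions from these points that are conditionally independent given $W$. This is the Yamada–Watanabe construction ([12], Section 5.3), and it yields a pair whose law is measurable in $(x,x')$. Hence a pair may be restarted at a stopping time from any two points determined by the past.

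As in [2], Section 4, two different solutions will be obtained as a weak limit of solutions that start close together. Our solutions might merge, so we push them apart whenever they come too close. The total size of the pushes will tend to zero.

PROPOSITION 4.5. *For each sufficiently small $\eta$ there are $r_1,p_1>0$ with the following property. For every probability measure $\nu$ on $\partial D$, there is a pair such that $X_0=X_0'$ has law $\nu$ and*
$$\mathbb P\Big(\sup_{t\le1}|X_t-X_t'|\ge r_1\Big)\ge p_1.$$

PROOF. Fix $e\in\mathbb R^{d-1}$ with $|e|_*=3$. Let $\varepsilon\in(0,1)$ be so small that $|z|_*\le4\varepsilon$ implies $|z|<r_0$. Put
$$\Pi(x)=\Gamma^{-1}\big(\Gamma(x)+\varepsilon(e,0)\big).$$
The points $x$ and $\Pi(x)$ satisfy (2.5). If $\eta$ is small, Proposition 2.2(b) shows that $z=\hat H(\Pi(x))-\hat H(x)$ satisfies $2\varepsilon\le|z|_*\le4\varepsilon$.

Start a pair with $X_0$ of law $\nu$ and $X_0'=\Pi(X_0)$. Write $y_t=h_d(X_t)$ and $z_t=\hat H(X_t')-\hat H(X_t)$. Each time $|z_t|_*$ reaches $\varepsilon$, move $X'$ to $\Pi(X_t)$ and restart the pair. Do this only before the time
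$$\tau=1\wedge\inf\{t:y_t=1\text{ or }|z_t|=r_0\},$$
and let the pair run freely afterwards. Let $\mathcal N$ be the number of restarts. By Lemma 4.3(a), $(X,X')\in\mathcal O$ up to time $\tau$.

At each restart, $V$ increases by at least
$$\Theta(2\varepsilon)-\Theta(\varepsilon)\ge\frac{\log2}{J(\varepsilon)},$$
while $\eta^2\chi$ changes by at most $c\eta^2/J(\varepsilon)$. We now fix $\eta$, independently of $\varepsilon$ and $\nu$, so that Proposition 4.4 holds and $F$ increases by at least $1/(2J(\varepsilon))$ at each restart. Constants below may depend on $\eta$, but not on $\varepsilon$ or $\nu$.

The martingale part of $F$ has a bounded integrand, because $|z|_*\ge\varepsilon$. Proposition 4.4 therefore gives
$$\frac{\delta\eta^2}2\,\mathbb EL_\tau+\frac{\mathbb E\mathcal N}{2J(\varepsilon)}\le2\,\mathbb EV(z_\tau)\le c.\tag{4.10}$$
More precisely, we first stop the construction just after the $j$th restart and obtain $\mathbb E(\mathcal N\wedge j)\le cJ(\varepsilon)$. So $\mathcal N<\infty$ a.s., the construction is defined for all time, and (4.10) follows by letting $j\to\infty$.

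The process $X$ is never moved, and $y_0=0$. By Lemma 3.1,
$$\tfrac12\mathbb E\tau\le\mathbb Ey_\tau^2\le\mathbb Ey_\tau\le2\,\mathbb EL_\tau.$$
One of the events $\{|z_\tau|=r_0\}$, $\{y_\tau=1\}$ and $\{\tau=1\}$ must occur. Hence, by (4.10),
$$1\le\mathbb P(|z_\tau|=r_0)+6\,\mathbb EL_\tau\le c\,\mathbb EV(z_\tau).$$
The function $V$ is bounded on $\{|z|\le r_0\}$ and tends to $0$ at the origin. So there are $r_1,p_1>0$, independent of $\varepsilon$ and $\nu$, such that
$$\mathbb P(|X_\tau-X_\tau'|\ge r_1)\ge\mathbb P(|z_\tau|\ge2r_1)\ge p_1.\tag{4.11}$$

It remains to let $\varepsilon\to0$. We have
$$X_t'=X_0+W_t+\Xi_t+\int_0^t\mathbf n(X_s')\,dL_s',$$
where $\Xi_t$ is the sum of the initial displacement and the jumps up to time $t$. By (4.10) and (2.2),
$$\mathbb E\sup_t|\Xi_t|\le c\varepsilon(1+\mathbb E\mathcal N)\le c\varepsilon+c\,\omega(\varepsilon)\to0.\tag{4.12}$$
Lemma 4.3(b) and (4.12) show that the continuous processes $(W,X,L,X'-\Xi,L')$ are tight along any sequence $\varepsilon\to0$, for locally uniform convergence. Take a subsequential weak limit and call it $(W,X,L,X',L')$.

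Extend $\mathbf n$ to $\mathbb R^d$ as a function of $\hat x$ alone; it is bounded and uniformly continuous. Stieltjes integrals of continuous functions against continuous nondecreasing functions converge when both converge locally uniformly. Together with (4.12), this shows that both limit processes satisfy (1.1), that they stay in $\overline D$, and that
$$\int_0^t\Gamma_d(X_s)\,dL_s=\int_0^t\Gamma_d(X_s')\,dL_s'=0.$$
Thus $L$ and $L'$ grow only on the boundary.

For each $t$, the increments of $W$ after time $t$ are independent of all five processes up to time $t$, and this independence passes to weak limits. So the limit is a pair. It has $X_0=X_0'$ with law $\nu$. The required inequality follows from (4.11) and (4.12), because the event in the statement is closed. $\square$

PROOF OF THEOREMS 1.1(b) AND 1.2(b). Theorem 1.1(b) will follow from Case I. In Theorem 1.2(b), the index $\gamma$ of $\omega$ is at most $1/2$, since otherwise $J$ is bounded and $I(\omega)=\infty$. If $\gamma=1/2$ we use Case II. If $\gamma<1/2$ we use Case I with an exponent $\gamma'\in(\gamma,1/2)$, because $C^{1+\gamma'}$ domains are then $C^{1,\omega}$.

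To reach higher dimensions, add horizontal coordinates on which $\Phi$ does not depend. Proposition 4.5 remains true, as one sees by appending the same independent Brownian coordinates to $X$ and $X'$.

Next we make the domain bounded. Let $E=\partial D\cap\{|\hat x|\le1\}$. By Lemma 4.3(b), every solution in $D$ satisfies
$$\sup_{t\le1}|X_t-X_0|\le7\sup_{t\le1}|W_t|.$$
So there is $R$ such that, for every $\nu$ carried by $E$, the processes in Proposition 4.5 differ before either leaves $B(0,R)$, with probability at least $p_1/2$. Let $D_0$ be a bounded smooth domain that agrees with the upper half-space in a sufficiently large ball. Then $\widetilde D=\Gamma^{-1}(D_0)$ is a bounded $C^{1,\omega}$ domain that agrees with $D$ in $B(0,R+1)$.

Fix $x$ in the closure of $\widetilde D$. Let $X$ be a solution in $\widetilde D$ starting from $x$, and let $T$ be its hitting time of $E$. The process enters the open set $\widetilde D$, and $E$ has positive harmonic measure from every interior point. Hence $\mathbb P(T<\infty)>0$. Let $\nu$ be the law of $X_T$ given $T<\infty$.

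Put $X'=X$ up to time $T$. After $T$, continue with the pair from Proposition 4.5, conditioned on its starting point being $X_T$, until one of the two processes leaves $B(0,R)$. From then on, continue with any pair in $\widetilde D$. The result is a pair in $\widetilde D$ that starts from $(x,x)$ and whose components differ with positive probability.

Finally, we rule out strong solutions by the argument of [7]. Suppose some solution starting from $x$ had the form $X=\Psi(W)$, with $\Psi$ measurable. The joint law of $(W,X)$ is unique, so every solution starting from $x$ would equal $\Psi(W)$ a.s. This is false for the pair just constructed. Thus $\widetilde D$ has property (N). $\square$
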